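\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\ima}{\operatorname{Im}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ul}{\mathrm{ul}}

\title[Soliton resolution and stability of breathers]{Soliton resolution for mKdV in $H^s$, $s>-\frac12$, with applications to the asymptotic stability of breathers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
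We prove soliton resolution for the real focusing modified Korteweg-de Vries (mKdV) equation, for all initial data in $H^s(\R)$, $s>-\frac12$. No smallness, spatial decay or spectral condition is assumed. The solution splits into explicit bound states of solitons and breathers, and a remainder that tends to zero in uniformly local norms. For data in the energy space, the remainder tends to zero in $L^\infty(\R)$. As an application, we show that a breather is asymptotically stable under all small $H^s$ perturbations if and only if it moves to the right, and that the limit is then a single breather with constant shifts. For the other breathers we characterize the perturbations for which convergence holds. The proof applies potential theory to the Jost solutions, viewed as bounded holomorphic functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with real-valued solutions of the focusing modified Korteweg-de Vries (mKdV) equation
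\begin{equation}\label{mKdV}
u_t+(u_{xx}+u^3)_x=0,\qquad (t,x)\in\R^2 .
\end{equation}
Harrop-Griffiths, Killip and Vi\c{s}an \cite{HKV} proved that, for every $s>-\frac12$, the flow of \eqref{mKdV} extends from the Schwartz class to a continuous map $\R\times H^s(\R)\to H^s(\R)$. The value $-\frac12$ is the scaling exponent. The word \emph{solution} will always refer to this flow. In addition to the solitons $\pm\sqrt{2c}\,\operatorname{sech}(\sqrt c\,(x-ct-x_0))$, $c>0$, the equation has the following localized solutions, found by Wadati \cite{W}.

\begin{defn}
For $\al,\bt>0$ and $x_1,x_2\in\R$, put $\delta:=\al^2-3\bt^2$ and $\ga:=3\al^2-\bt^2$. The breather with these parameters is
\[
B(t,x;\al,\bt,x_1,x_2):=2\sqrt2\,\partial_x\arctan\Big(\frac{\bt\sin(\al(x+\delta t+x_1))}{\al\cosh(\bt(x+\ga t+x_2))}\Big).
\]
Its velocity is $-\ga$.
\end{defn}

Alejo and Mu\~noz proved that breathers are orbitally stable in $H^2$ \cite{AM1}, and then in $H^1$ \cite{AM2}. Koch and Tataru \cite{KT2} later obtained the orbital stability of all multi-solitons, breathers included, in $H^s$ for every $s>-\frac12$. Less is known about the limit of the perturbed solution. In \cite{AM2} it is shown to approach a breather with time-dependent shifts in $H^1(x\geq c_0t)$, a region that contains the breather only if $\ga<0$. Chen and Liu \cite{CL} treat all values of $\ga$, for generic data in weighted Sobolev spaces. Our first result settles the question without weights, in the whole well-posedness range.

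To state it, put $q:=u/\sqrt2$ and consider the Zakharov-Shabat system \cite{ZS}
\begin{equation}\label{ZS}
f_x=\begin{pmatrix}-iz&q\\-q&iz\end{pmatrix}f,\qquad z=\xi+i\eta .
\end{equation}
The reciprocal $a(z)$ of its transmission coefficient is holomorphic in the upper half-plane $\C_+$ and conserved by the flow (see Section \ref{S2}). The zeros $\la$ of $a$ are the \emph{eigenvalues} of $u_0=u(0)$, and their orders $m_\la$ are the \emph{multiplicities}. We define the phase and the \emph{velocity} of a point $z$ by
\begin{equation}\label{theta}
\theta(z;t,x):=2xz+8tz^3,\quad V(z):=4\eta^2-12\xi^2,\quad\hbox{so that}\quad \ima\theta=2\eta\,(x-tV(z)).
\end{equation}
A breather has two eigenvalues $\frac12(\pm\al+i\bt)$, both of velocity $-\ga$. Given $s>-\frac12$, we call $\sigma$ \emph{admissible} if $\sigma<s$, or if $\sigma=s\in(-\frac12,\frac12)\cup\{1\}$.

\begin{thm}\label{T1}
Let $s>-\frac12$ and $\al,\bt,\ve>0$. There is $\ve_0>0$ such that, whenever
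\[
\|u_0-B(0,\cdot\,;\al,\bt,0,0)\|_{H^s(\R)}<\ve_0,
\]
there is a breather $B^*$ with constant parameters $\al^*,\bt^*,x_1^*,x_2^*$ and velocity $-\ga^*$, with $|\al^*-\al|+|\bt^*-\bt|+|x_1^*|+|x_2^*|<\ve$, for which the following holds.
\begin{enumerate}
\item If $\ga<0$, then for all $R>0$ and all admissible $\sigma$,
\begin{equation}\label{AS}
\lim_{t\to+\infty}\|u(t)-B^*(t)\|_{H^\sigma(|x+\ga^*t|<R)}=0 .
\end{equation}
If $s\in\{0,1\}$, we also have $\|u(t)-B^*(t)\|_{H^s(x>\ve t)}\to0$.
\item If $\ga\geq0$, then \eqref{AS} holds if and only if $\frac12(\pm\al^*+i\bt^*)$ are the only eigenvalues of $u_0$ with odd multiplicity and velocity $-\ga^*$.
\end{enumerate}
Moreover, if $\ga\geq0$ there are Schwartz data, arbitrarily close to $B(0,\cdot\,;\al,\bt,0,0)$ in every $H^s$, such that no weak limit of $u(t,\cdot-\ga t)$ as $t\to+\infty$ is a breather profile.
\end{thm}

Theorem \ref{T1} comes from a description of \emph{all} solutions, in which the following objects appear.

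\begin{defn}\label{DefS}
Let $\La\subset\C_+$ be a finite set, invariant under $\la\mapsto-\bar\la$, and let $c=(c_\la)_{\la\in\La}$ be nonzero numbers with $c_{-\bar\la}=\bar c_\la$. Put $g_\la:=c_\la e^{i\theta(\la;t,x)}$ and
\begin{equation}\label{Nsol}
S[\La,c](t,x):=-2\sqrt2\,i\sum_{\nu\in\La}\rho_\nu,\qquad\hbox{where}\quad \sum_{\nu\in\La}\frac{1+g_\la\bar g_\nu}{\la-\bar\nu}\,\rho_\nu=g_\la\quad(\la\in\La).
\end{equation}
If $\La$ is infinite and bounded, with $\sum_\La\ima\la<\infty$, we define $S[\La,c]$ as the uniform limit of these functions along finite symmetric subsets (see Lemma \ref{LS}).
\end{defn}

This is the classical multi-soliton formula. A single point $\La=\{i\eta\}$ gives the solitons of speed $4\eta^2$. The pair $\La=\{\la,-\bar\la\}$, with $\la=\frac12(\al+i\bt)$ and $c_\la=e^{i\al x_1-\bt x_2}$, gives $B(t,x;\al,\bt,x_1,x_2)$. When all points of $\La$ have the same velocity, we call $S[\La,c]$ a \emph{bound state}.

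To each eigenvalue $\la$ of $u_0$ we attach the $m_\la$ trajectories
\begin{equation}\label{traj}
X_{\la,k}(t):=V(\la)\,t+\frac{2k+1-m_\la}{2\ima\la}\,\log t,\qquad 0\leq k<m_\la .
\end{equation}
Let $X_j(t)=v_jt+\ell_j\log t$, $j=1,2,\dots$, be the distinct functions in this family. The list may be empty, finite or infinite. Let $\La_j$ be the set of eigenvalues having $X_j$ as one of their trajectories. Finally, fix $\chi\in C_c^\infty(\R)$ with $\chi=1$ on $[0,1]$, and put $\|f\|_{H^\sigma_\ul}:=\sup_{y\in\R}\|\chi f(y+\cdot)\|_{H^\sigma}$.

\begin{thm}[Soliton resolution]\label{T2}
Let $s>-\frac12$, and let $u_0\in H^s(\R)$ be arbitrary. There are nonzero constants $c_{j,\la}$, $\la\in\La_j$, such that the bound states
\begin{equation}\label{Sj}
S_j(t,x):=S\big[\La_j,(t^{2\ell_j\ima\la}c_{j,\la})_{\la\in\La_j}\big](t,x)
\end{equation}
satisfy, for every admissible $\sigma$,
\begin{equation}\label{Res}
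\lim_{J\to\infty}\ \limsup_{t\to+\infty}\Big\|u(t)-\sum_{j\leq J}S_j(t)\Big\|_{H^\sigma_\ul}=0 .
\end{equation}
If $s\geq0$, then $\sum_j\sup_{t>0}\|S_j(t)\|_{L^\infty}<\infty$. If $s>\frac12$, and in particular for all data in the energy space,
\begin{equation}\label{ResInf}
\lim_{t\to+\infty}\Big\|u(t)-\sum_jS_j(t)\Big\|_{L^\infty(\R)}=0 .
\end{equation}
\end{thm}

There are no modulation parameters in this statement. If the eigenvalues are simple, then $\ell_j=0$ and each $S_j$ is an exact solution of \eqref{mKdV}. If moreover only $\la$ and $-\bar\la$ share a velocity, each $S_j$ is one soliton or one breather. If there are no eigenvalues, the solution decays, whatever its size. Negative times are covered by the symmetry $u(t,x)\mapsto u(-t,-x)$.

The remainder does not tend to zero in $L^2(\R)$ in general, but we can locate its mass. The function $-\log|a|$ is the potential of a positive measure $\mu_a$ on the closed half-plane $\overline{\C}_+$, see \eqref{Riesz}. This measure gives mass $2m_\la\ima\la$ to each eigenvalue, and the rest of it is carried by $\R$.

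\begin{thm}\label{T3}
Let $u_0\in L^2(\R)$. Then $4\mu_a(\overline\C_+)=\|u_0\|_{L^2}^2$, and for every $v\in\R$ with $\mu_a(\{V=v\})=0$,
\begin{equation}\label{Mass}
\lim_{t\to+\infty}\int_{vt}^\infty u^2(t,x)\,dx=4\mu_a(\{V>v\}).
\end{equation}
If in addition $v>0$ and $u_0\in H^s(\R)$ with $s\in\{0,1\}$, then only finitely many $v_j$ exceed $v$, and
\begin{equation}\label{Cone}
\lim_{t\to+\infty}\Big\|u(t)-\sum_{v_j>v}S_j(t)\Big\|_{H^s(x>vt)}=0 .
\end{equation}
\end{thm}

The closest earlier result is the soliton resolution theorem of Chen and Liu \cite{CL}. It requires weighted data, with finitely many simple eigenvalues and no real zeros of $a$. Under these hypotheses it gives more than we do, namely decay rates and the asymptotic profile of the radiation; we obtain neither. In unweighted spaces, asymptotic stability for KdV-type equations goes back to Martel and Merle \cite{MM}, whose monotonicity method applies to waves that move away from the radiation. For the Benjamin-Ono equation, Gassot, G\'erard and Miller \cite{GGM} proved soliton resolution for decaying data, and Badreddine, Killip and Vi\c{s}an \cite{BKV} identified the limits of all $L^2$ solutions on windows moving at constant speed. The latter is the result nearest in spirit to Theorem \ref{T2}. Both works use an explicit formula for the solution that is not available here. The logarithmic separation in \eqref{traj} is known for exact multiple-pole solutions \cite{ZS,WO,Sc}. The examples in Theorem \ref{T1} are two-breather solutions, like those mentioned in \cite{AM2}, but with equal velocities.

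Let us describe the proof. We identify all weak limits $w$ of $q(t_n,x_n+\cdot)$ as $t_n\to+\infty$. That such limits should be reflectionless is suggested by Remling's theorem \cite{Re} on translates of Jacobi matrices, although our argument is different. The normalized Jost solutions are holomorphic and bounded by one in $\C_+$. Passing to the limit in them gives a factorization $a=a_-a_+a_w$, whose factors account for what lies far to the left of $x_n$, far to the right, and nearby. Let $v=\lim x_n/t_n$. The maximum principle shows that $a_-$ takes the part of $\mu_a$ in $\{V<v\}$, and $a_+$ the part in $\{V>v\}$.

The set $\{V=v\}$ requires two further arguments. Its real points are the stationary points of the phase. An atom of $\mu_a$ at such a point is an essential singularity of $a$, of the type met in the rogue waves of infinite order \cite{BLM}. We rescale around the atom and use a theorem of Eremenko and Sodin on subharmonic functions to show that $a_-$ and $a_+$ share all of it. The proportion is independent of the sequence $t_n$, and this is why the shifts converge. The eigenvalues on $\{V=v\}$ are handled with the Pad\'e approximants of the exponential.

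Section \ref{S2} constructs the Jost solutions, and Section \ref{S3} studies multi-soliton profiles. The three parts of $\mu_a$ just described are treated in Sections \ref{S4}, \ref{S5} and \ref{S6}. Theorems \ref{T2} and \ref{T3} are proved in Section \ref{S7}, and Theorem \ref{T1} in Section \ref{S8}.

\section{Jost solutions at low regularity}\label{S2}

From now on $s>-\frac12$ and all potentials are real. We write $|\cdot|$ for the Euclidean norm on $\C^2$, $e_1,e_2$ for the standard basis, and $\|\cdot\|$ for the operator norm.

The orbit $\{q(t)\}_{t\in\R}$ is bounded in $H^s$, in terms of $\|q(0)\|_{H^s}$ only \cite{KT1,KVZ}. If $s<\frac12$ it is also equicontinuous, that is, $\sup_t\int_{|\xi|>R}\langle\xi\rangle^{2s}|\hat q(t)|^2\to0$ as $R\to\infty$ \cite[Sections 4 and 8]{HKV}. The same is true for $s=1$, see Appendix \ref{App}. Let $\mathcal O$ be the weak closure in $H^s$ of the set of all translates $q(t,x+\cdot)$. By Rellich's theorem and equicontinuity,
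\begin{equation}\label{compact}
\hbox{weakly convergent sequences in $\mathcal O$ converge in $H^\sigma_\loc$ for all admissible $\sigma$.}
\end{equation}

Put $\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$, $\mathsf J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $\tilde q(x)=\int_0^xq$. The substitution $f=e^{\tilde q\mathsf J}g$ turns \eqref{ZS} into $g_x=-ize^{-\tilde q\mathsf J}\sigma_3e^{\tilde q\mathsf J}g$. This system has continuous coefficients, and it defines \eqref{ZS} for $q\in H^s$. The transfer matrix from $x$ to $x'$ has determinant one and norm at most $e^{|\eta||x-x'|}$. The map $x\mapsto \mathbf 1_{[0,x]}$ is continuous with values in $H^{-s}$. Hence weak convergence of potentials implies locally uniform convergence of their primitives, and of the transfer matrices.

The next lemma is essentially known (see \cite{KT1}); we include a short proof.

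\begin{lem}\label{Jost}
For $q\in H^s$ there are unique functions $\psi_\pm(z;x)$, holomorphic in $z\in\C_+$, such that $e^{\pm izx}\psi_\pm$ solve \eqref{ZS}, $\psi_-\to e_1$ as $x\to-\infty$, and $\psi_+\to e_2$ as $x\to+\infty$. Moreover:
\begin{enumerate}
\item $0<|\psi_\pm|\leq1$ and $\psi_\pm(-\bar z;x)=\overline{\psi_\pm(z;x)}$.
\item $\psi_\pm(\cdot\,;x)$ depends continuously on $q\in H^s$, locally uniformly in $\C_+$.
\item As $\ka\to+\infty$, $\psi_-(i\ka;x)\to e_1$ and $\psi_+(i\ka;x)\to e_2$, uniformly in $x$ and on bounded sets of $H^s$. Also $-2\ka\,\psi_{-,2}(i\ka;\cdot)/\psi_{-,1}(i\ka;\cdot)\to q$ as distributions.
\item A solution $f$ of \eqref{ZS} with $e^{\mp izx}f$ bounded as $x\to\pm\infty$ is a multiple of $e^{\pm izx}\psi_\pm$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $s<0$. It is enough to treat $\psi_-$, since reflecting $x$ and exchanging the two components gives $\psi_+$. For Schwartz $q$ the function $\psi_-$ is classical, and $\partial_x|\psi_-|^2=-4\eta|\psi_{-,2}|^2$ gives $|\psi_-|\leq1$.

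Fix $r\in(\frac12,1+s)$. The operator $R_\ka:=(2\ka+\partial_x)^{-1}$ has norm $O(\ka^{r-s-1})$ from $H^s$ to $H^r$. Also, $H^r$ is an algebra of multipliers of $H^s$. Thus, for $q$ in a bounded set of $H^s$ and $\ka$ large, the contraction principle solves the Riccati equation
\begin{equation}\label{Ric}
m=-R_\ka(q+qm^2).
\end{equation}
The solution is Lipschitz in $q$, and $\|m\|_{H^r}=O(\ka^{r-s-1})$. For Schwartz $q$, substitution in \eqref{ZS} shows that
\begin{equation}\label{Ric2}
\psi_-(i\ka;x)=\exp\Big(\int_{-\infty}^xqm\Big)\binom{1}{m(x)} .
\end{equation}
Indicator functions of half-lines are multipliers of $H^{-s}$, so the integral is $O(\|q\|_{H^s}\|m\|_{H^r})$. Hence \eqref{Ric2} extends continuously to $q\in H^s$, uniformly in $x$.

Vitali's theorem now extends $\psi_-$ to all $q\in H^s$ and $z\in\C_+$, and gives (2). It also propagates the limit $\psi_-\to e_1$ as $x\to-\infty$ from $z=i\ka$ to all $z$. Properties (1) and (3) follow from the construction; for the last claim in (3), use $2\ka m=-q-qm^2-m_x$. For (4) and uniqueness, note that the Wronskian of two such solutions is constant and tends to zero at the relevant infinity.
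\end{proof}

We set $a=a_q:=\det(\psi_-,\psi_+)$. It does not depend on $x$, and $|a|\leq|\psi_-||\psi_+|\leq1$ and $a(i\ka)\to1$. At an eigenvalue $\la$, the \emph{norming constant} $c_\la\neq0$ is defined by
\[
\psi_-(\la;x)=-c_\la e^{2i\la x}\psi_+(\la;x).
\]
If $\la=\xi+i\eta$ is an eigenvalue with $|\xi|\leq\eta$, then $|a(i\eta)|\leq|i\eta-\la|/|i\eta-\bar\la|\leq5^{-1/2}$. By Lemma \ref{Jost}(3),
\begin{equation}\label{cone}
\hbox{the eigenvalues in $\{|\xi|\leq\eta\}$ are bounded in terms of $\|q\|_{H^s}$.}
\end{equation}
In particular, the eigenvalues of a given velocity form a bounded set. By the Blaschke condition their imaginary parts are summable, so \eqref{Sj} makes sense.

\begin{lem}\label{Fact}
Let $w_n\rightharpoonup w$ in $H^s$. Suppose that the Jost solutions of $w_n$ at $x=0$ converge to $\Psi_\pm$, locally uniformly in $\C_+$, and let $\varphi_\pm$ be those of $w$ at $x=0$. Then there are holomorphic functions $a_\pm$, with $|a_\pm|\leq1$, such that
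\[
\Psi_\pm=a_\pm\varphi_\pm,\qquad \lim a_{w_n}=a_-a_+a_w .
\]
As $\ka\to+\infty$, $a_\pm(i\ka)\to1$ at a rate depending only on $\sup_n\|w_n\|_{H^s}$.
\end{lem}

\begin{proof}
The transfer matrices converge, so the Jost solutions of $w_n$ converge at every $x$. The limits $\Psi_\pm(z;x)$ are bounded by one, and $e^{\pm izx}\Psi_\pm$ solve \eqref{ZS} with potential $w$. Lemma \ref{Jost}(4) gives the factors $a_\pm$, and letting $x\to\pm\infty$ gives $|a_\pm|\leq1$. Now take determinants and use Lemma \ref{Jost}(3).
\end{proof}

We next recall some potential theory (see \cite[Section 16.1]{Ho}). A superharmonic function $p\geq0$ on $\C_+$ has a unique representation
\begin{equation}\label{Riesz}
p(z)=d\ima z+\int_{\overline\C_+}K(z,\omega)\,d\mu[p](\omega),\qquad d\geq0,\quad\mu[p]\geq0,
\end{equation}
where
\[
K(z,\omega):=\frac1{2\ima\omega}\log\Big|\frac{z-\bar\omega}{z-\omega}\Big|\quad(\omega\in\C_+),\qquad K(z,\omega):=\frac{\ima z}{|z-\omega|^2}\quad(\omega\in\R).
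\]
For a holomorphic scalar or vector function $F\not\equiv0$ with $|F|\leq1$, we put $\mu_F:=\mu[-\log|F|]$. We will use the following facts.
\begin{itemize}
\item[(P1)] For scalar $f$ we have $\mu_{fF}=\mu_f+\mu_F$. On $\C_+$, the measure $\mu_f$ is the sum of $2\ima\la\,\delta_\la$ over the zeros of $f$, repeated with multiplicity. If $f(i\ka)\to1$ as $\ka\to\infty$, then $d=0$ and $\mu_f$ determines $f$.
\item[(P2)] The restriction of $\mu[p]$ to $\R$ is the vague limit of $\pi^{-1}p(\xi+i\eta)\,d\xi$ as $\eta\downarrow0$.
\item[(P3)] If $p_n\to p$ in $L^1_\loc(\C_+)$, then $\mu[p_n]\to\mu[p]$ vaguely on $\overline\C_+$. This applies to $p_n=-\log|F_n|$ if $F_n\to F\not\equiv0$ locally uniformly.
\item[(P4)] For $\xi_0\in\R$, the measure of $\zeta\mapsto N^{-1}p(\xi_0+\zeta/N)$ is the image of $\mu[p]$ under $\omega\mapsto N(\omega-\xi_0)$. As $N\to\infty$, this function tends to $\mu[p](\{\xi_0\})K(\zeta,0)$ in $L^1_\loc$. If $p\leq CK(\cdot,0)$, then $\mu[p]$ is finite and $Rp(R\zeta)\to\mu[p](\overline\C_+)K(\zeta,0)$ in $L^1_\loc$ as $R\to\infty$.
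\end{itemize}
For (P3), observe that $\omega\mapsto(1+|\omega|^2)K(\cdot,\omega)$ is continuous from $\overline\C_+\cup\{\infty\}$ to $L^1_\loc(\C_+)$, with value $\ima z$ at $\infty$; then use weak compactness and the uniqueness in \eqref{Riesz}. Property (P4) follows from the homogeneity of $K$, Fatou's lemma and dominated convergence.

\begin{lem}\label{NoBdry}
For every $q\in H^s$ and $x\in\R$, the measures $\mu_{\psi_\pm(\cdot;x)}$ vanish on $\R$.
\end{lem}

\begin{proof}
The bound on transfer matrices gives $\big|\log|\psi_-(z;x)|-\log|\psi_-(z;x')|\big|\leq2\eta|x-x'|$. By (P2), the restriction $\mu$ of $\mu_{\psi_-(\cdot;x)}$ to $\R$ does not depend on $x$. But $\int K(i,\omega)\,d\mu(\omega)\leq-\log|\psi_-(i;x)|$, which tends to zero as $x\to-\infty$. The case of $\psi_+$ is the same.
\end{proof}

\begin{lem}\label{Maj}
Let $\xi_0\in\R$, $D_r:=\{z\in\C_+:|z-\xi_0|<r\}$ and $D':=\{|z-\xi_0-\frac{ir}2|<\frac r4\}$. Let $f\not\equiv0$ be holomorphic in $\C_+$ with $|f|\leq1$. Let $F$ be an entire matrix function with $\|F\|\leq1$ on $\R$ and $\|fF\|\leq A$ on $D_r$, where $A\geq1$. Then, with an absolute constant $C$,
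\[
\log\|F(z)\|\leq C\,\frac{\ima z}r\,\inf_{D'}\log\frac A{|f|},\qquad z\in D_{r/2}.
\]
\end{lem}

\begin{proof}
Let $h$ be the harmonic function in $D_r$ with boundary values $\log^+\|F\|$. Then $\log\|F\|\leq h$. The subharmonic function $h+\log(|f|/A)$ has nonpositive upper limits on $\partial D_r$, so $h\leq\log(A/|f|)$. Since $h\geq0$ vanishes on the diameter, the boundary Harnack inequality gives $h(z)\leq Cr^{-1}\ima z\,\inf_{D'}h$ on $D_{r/2}$.
\end{proof}

Apart from the a priori bounds, the equation enters the proof only through the next identity. Let $\psi_\pm(z;t,x)$ be the Jost solutions of $q(t)$, and put $\psi^0_\pm(z):=\psi_\pm(z;0,0)$.

\begin{prop}\label{Prop}
The function $a$ does not depend on $t$. For each $(t,x)$ there is an entire matrix function $T(z)$, with $\det T=1$ and $T$ unitary on $\R$, such that for $z\in\C_+$ and $y\in\C^2$,
\begin{gather}
T\psi^0_-=e^{-i\theta/2}\psi_-(z;t,x),\qquad T\psi^0_+=e^{i\theta/2}\psi_+(z;t,x),\label{T0}\\
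a\,Ty=\det(y,\psi_+^0)\,e^{-i\theta/2}\psi_-(z;t,x)+\det(\psi_-^0,y)\,e^{i\theta/2}\psi_+(z;t,x).\label{Key}
\end{gather}
\end{prop}

\begin{proof}
For Schwartz solutions it is classical that $e^{\pm i\theta/2}\psi_\pm$ solve both \eqref{ZS} and
\[
f_t=\big[(-4iz^3+2izq^2)\sigma_3+2izq_x\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)+(4z^2q-q_{xx}-2q^3)\mathsf J\big]f .
\]
Let $T$ be the joint fundamental matrix that equals $I$ at $(0,0)$. Both coefficient matrices are traceless and polynomial in $z$, and they are skew-Hermitian for real $z$. This gives the properties of $T$, the identities \eqref{T0}, and the conservation of $a$. Then \eqref{Key} is Cramer's rule.

In general, approximate $q(0)$ in $H^s$ by Schwartz data. The Jost solutions at times $0$ and $t$ converge, by well-posedness and Lemma \ref{Jost}(2). By \eqref{Key}, the approximations satisfy $\|aT\|\leq2e^{|\ima\theta|/2}$ in $\C_+$. Lemma \ref{Maj} bounds the matrices $T$ uniformly on compact subsets of $\overline\C_+$, and the symmetry $T(\bar z)^*=T(z)^{-1}$ extends the bound to $\C$. We conclude with Montel's theorem.
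\end{proof}

\section{Multi-soliton profiles}\label{S3}

Put $b_\La(z):=\prod_{\la\in\La}\frac{z-\la}{z-\bar\la}$. We recall the dressing construction (see \cite{ZS} and \cite[Part I, Chapter II]{FT}). Let $\La=\{\la_1,\dots,\la_N\}$ and $\mathbf v_\la:=(1,g_\la)^{T}$. Define $M_0:=I$ and
\begin{equation}\label{BP}
M_j(z):=\Big(I-\frac{\la_j-\bar\la_j}{z-\bar\la_j}\Pi_j\Big)M_{j-1}(z),
\end{equation}
where $\Pi_j$ is the orthogonal projection onto $\C M_{j-1}(\la_j)\mathbf v_{\la_j}$. Each factor is contractive in $\C_+$ and unitary on $\R$. The matrix $M:=M_N$ has determinant $b_\La$ and satisfies $M(\la)\mathbf v_\la=0$ for $\la\in\La$.

Since $M(\bar z)^*=M(z)^{-1}$, we can write $M(z)=I-\sum_\nu\mathbf r_\nu\mathbf v_\nu^*/(z-\bar\nu)$. The second components of the $\mathbf r_\nu$ solve the system in \eqref{Nsol}, whose matrix is $-i$ times a positive definite one. Hence, if $M=I+\sum_{k\geq1}M^{(k)}z^{-k}$ at infinity,
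\begin{equation}\label{SM}
S[\La,c]=2\sqrt2\,i\,M^{(1)}_{21}=4\sqrt2\sum_j\ima\la_j\,(\Pi_j)_{21}.
\end{equation}
It is classical that $S[\La,c]$ is a real Schwartz solution of \eqref{mKdV}, whose Jost solutions are the columns of $M$. In particular its function $a$ is $b_\La$, and its norming constants at $t=0$ are the $c_\la$.

\begin{lem}\label{LS}
Let $\La$ be symmetric and bounded, with $\sum_\La\ima\la<\infty$. Then $S[\La,c]$ is well defined, and for every symmetric $\La'\subset\La$,
\begin{equation}\label{tail}
\|S[\La,c]-S[\La',c]\|_{L^\infty}\leq2\sqrt2\sum_{\La\setminus\La'}\ima\la .
\end{equation}
Each $x$-derivative of $S[\La,c]$ is bounded uniformly in $c$. The map $c\mapsto S[\La,c](0,\cdot)$ is continuous from pointwise convergence to $C^\infty_\loc$. If the moduli $|c_\la|$ are fixed, then $S[\La,c](0,x)\to0$ as $|x|\to\infty$, uniformly in $c$.
\end{lem}

\begin{proof}
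For finite sets, list $\La'$ first and use \eqref{SM} with $|(\Pi_j)_{21}|\leq\frac12$. This gives \eqref{tail}, and therefore the existence of the limit in Definition \ref{DefS}.

By \eqref{BP} and Cauchy's estimates on a large circle, each $M^{(k)}$ is bounded in terms of $k$, $\sup|\la|$ and $\sum\ima\la$. Equation \eqref{ZS} gives $\partial_xM^{(k)}=-i[\sigma_3,M^{(k+1)}]+q\mathsf JM^{(k)}$, with $q=2iM^{(1)}_{21}$. By induction all derivatives are bounded in the same way.

For finite $\La$, continuity in $c$ is clear from \eqref{Nsol}. So is the decay, because the Cauchy matrix $(1/(\la-\bar\nu))$ is invertible and the $g_\la$ tend together to $0$ or to $\infty$. The general case follows from \eqref{tail}.
\end{proof}

\begin{lem}\label{Inv}
Let $w\in H^s$ satisfy $\mu_{a_w}=\sum_{\la\in\La}2\ima\la\,\delta_\la$, where $\La$ is a bounded set of distinct points. Let $c^w$ be its norming constants. Then $a_w=b_\La$ and $\sqrt2\,w=S[\La,c^w](0,\cdot)$. In particular, $w=0$ if $\La$ is empty.
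\end{lem}

\begin{proof}
We have $a_w=b_\La$ by (P1). Fix $x$, and let $\Phi(z)$ be the matrix whose columns are the Jost solutions of $w$ at $x$. The columns have norm at most one and $|\det\Phi|=1$ a.e.\ on $\R$, so the boundary values of $\Phi$ are unitary.

Enumerate $\La$ and define $M_j$ by \eqref{BP}, with $g_\la=c^w_\la e^{2i\la x}$. Since $\Phi(\la)\mathbf v_\la=0$, induction on $j$ shows that $\Phi M_j^{-1}$ has no poles in $\C_+$. It is bounded and has unitary boundary values, so it is contractive. The products $M_j$ converge to a limit $M$ with determinant $b_\La$, and
\[
\|M(i\ka)-M_j(i\ka)\|\leq2\ka^{-1}\sum_{k>j}\ima\la_k .
\]
Thus $\Phi=EM$, where $E$ is holomorphic and contractive with $\det E=1$. Such an $E$ is a constant unitary matrix, and $z=i\ka\to i\infty$ shows that $E=I$. By \eqref{SM}, $-2\ka\,\Phi_{21}(i\ka)\to S[\La,c^w](0,x)/\sqrt2$, boundedly in $x$. Lemma \ref{Jost}(3) identifies this limit with $w$.
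\end{proof}

\section{Limit profiles and non-stationary velocities}\label{S4}

We say that a sequence $(t_n,x_n)$ with $t_n\to+\infty$ is \emph{convergent} if
\[
\frac{x_n}{t_n}\to v\in[-\infty,+\infty],\qquad q(t_n,x_n+\cdot)\rightharpoonup w\hbox{ in }H^s,\qquad\psi^n_\pm:=\psi_\pm(\cdot\,;t_n,x_n)\to\Psi_\pm,
\]
the last limit being locally uniform in $\C_+$. Every sequence with $t_n\to+\infty$ has a convergent subsequence.

In Sections \ref{S4}--\ref{S6} we fix a convergent sequence. We write $\theta_n$ and $T_n$ for the phase and the matrix $T$ at $(t_n,x_n)$. Lemma \ref{Fact} gives $\Psi_\pm=a_\pm\varphi_\pm$ and $a=a_-a_+a_w$. By (P1) and Lemma \ref{NoBdry},
\begin{equation}\label{split}
\mu_a=\mu_{a_-}+\mu_{a_+}+\mu_{a_w},\qquad\hbox{and}\qquad\mu_{\Psi_\pm}=\mu_{a_\pm}\ \hbox{ on }\R .
\end{equation}

\begin{prop}\label{NonStat}
We have $\mu_{a_-}=\mu_a$ on $\{V<v\}$ and $\mu_{a_+}=\mu_a$ on $\{V>v\}$. In particular, $\mu_{a_w}$ is carried by $\{V=v\}$.
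\end{prop}

\begin{proof}
By \eqref{split} it suffices to prove that $\mu_{a_-}\geq\mu_a$ on the set $\Omega:=\{z\in\overline\C_+:V(z)<v\}$; the other case is symmetric. On a compact subset of $\Omega$, \eqref{theta} gives $\ima\theta_n\geq c\,\eta\,t_n$ for some $c>0$ and all large $n$. The entire function $F_n:=e^{i\theta_n/2}T_n$ has norm one on $\R$. By \eqref{Key},
\[
aF_ny=\det(y,\psi_+^0)\,\psi^n_-+e^{i\theta_n}\det(\psi^0_-,y)\,\psi^n_+ .
\]
Thus $aF_n$ converges locally uniformly in $\Omega\cap\C_+$. By the maximum principle around the zeros of $a$, so does $F_n$. Its limit $F$ is holomorphic and satisfies
\begin{equation}\label{aF}
|a|\,\|F\|=|a_-|\,|\varphi_-|\,|\psi_+^0| .
\end{equation}
Since $\varphi_-$ and $\psi^0_+$ have no zeros, $a_-$ vanishes in $\Omega\cap\C_+$ to at least the same order as $a$.

Now let $\xi_0\in\Omega\cap\R$. On a small half-disc centered at $\xi_0$ we have $\|aF_n\|\leq2$ for large $n$. Lemma \ref{Maj} gives $\log\|F\|\leq C\eta$ near $\xi_0$. Take logarithms in \eqref{aF}, and apply (P2) and Lemma \ref{NoBdry}. We obtain $\mu_a\leq\mu_{a_-}$ on a real neighborhood of $\xi_0$.
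\end{proof}

\section{Atoms at the stationary points}\label{S5}

The set $\{V=v\}\cap\R$ has at most two points. This section shows that they do not contribute to $w$.

\begin{prop}\label{Atom}
Let $\xi_0\in\R$ with $V(\xi_0)=v$. Then $\mu_{a_w}(\{\xi_0\})=0$. If $x_n=vt_n+O(\log t_n)$, the two numbers $\mu_{a_\pm}(\{\xi_0\})$ depend only on $\xi_0$ and $\mu_a(\{\xi_0\})$, and not on the sequence.
\end{prop}

We will use the following result, which is due to Eremenko and Sodin \cite{ES} and, without any continuity assumption, to Eremenko, Fuglede and Sodin \cite{EFS}. See also the survey \cite{E}.

\begin{thm}[\cite{ES,EFS}]\label{ESthm}
Let $U_1,U_2,U_3$ be subharmonic in a plane domain. If the three functions $\min(U_i,U_j)$, $i\neq j$, are subharmonic, then so is $\min(U_1,U_2,U_3)$.
\end{thm}

We first study the problem that appears after rescaling. The uniqueness argument below is the usual one for harmonic maps into a tree (compare \cite{GS}).

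\begin{lem}\label{Rigid}
Let $\mu_0>0$, put $h:=\mu_0K(\cdot,0)$, and let $\Theta$ be a nonconstant real polynomial. Let $p_\pm\geq0$ be superharmonic in $\C_+$. Let $g\geq0$ be subharmonic in $\C_+$, with $g(\zeta)\leq C\ima\zeta$ near $0$. Put
\[
L_1:=-p_-+\tfrac12\ima\Theta+\tfrac12h,\qquad L_2:=-p_+-\tfrac12\ima\Theta+\tfrac12h,\qquad L_3:=g-\tfrac12h,
\]
and assume that, whenever $\{i,j,k\}=\{1,2,3\}$,
\begin{equation}\label{trop}
L_i+L_j\geq0,\qquad L_k\leq\max(L_i,L_j).
\end{equation}
Then $\mu[p_-](\overline\C_+)+\mu[p_+](\overline\C_+)=\mu_0$. Moreover, $\mu_0$ and $\Theta$ determine $(p_-,p_+,g)$.
\end{lem}

\begin{proof}
\emph{Step 1: structure.} The inequality $L_1+L_2\geq0$ says that $p_-+p_+\leq h$. The functions $L_j$ are subharmonic, and by \eqref{trop} their maximum $L$ is attained at least twice at every point. Hence $U_j:=L_j+L$ satisfies $\min(U_i,U_j)=L_i+L_j$. By Theorem \ref{ESthm},
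\[
e:=\min_jU_j=\min_{i\neq j}(L_i+L_j)=L_1+L_2+L_3-L
\]
is subharmonic. We have $0\leq e\leq L_1+L_2\leq h$, and $h$ tends to zero at infinity and on $\R\setminus\{0\}$. Also $e\leq L_1+L_3\leq g+\frac12\ima\Theta$, which tends to zero at the origin. The maximum principle gives $e=0$.

It follows that, at each point, $(L_1,L_2,L_3)$ is a permutation of $(L,L,-L)$ with $L\geq0$. In particular,
\begin{equation}\label{tripod}
L_k=-\min(L_i,L_j).
\end{equation}
The left side is upper semicontinuous and the right side is lower semicontinuous, so all the $L_j$ are continuous. Near a point where $L>0$, two of them coincide and are opposite to the third, so all three are harmonic there.

\emph{Step 2: masses.} Where $|\ima\Theta|>h$ we have $L_1\neq L_2$. There $L_1+L_2=0$, that is, $p_-+p_+=h$. Choose a closed disc $\Delta\subset\C_+$ on which the leading term of $\Theta$ has nonzero imaginary part. Then $p_-+p_+=h$ on $R\Delta$ for all large $R$. The last statement of (P4) gives the identity for the masses.

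\emph{Step 3: uniqueness.} Let primes denote a second solution, and put $D:=\max_j|L_j-L_j'|$. The difference of two permutations of $(L,L,-L)$ and $(L',L',-L')$ has largest and smallest entries of equal modulus and opposite sign. Therefore
\[
D=\max_j(L_j-L_j')=\max_j(L'_j-L_j).
\]
Near a point where $L'>0$ the $L'_j$ are harmonic, so $D$ is subharmonic by the first formula. Near a point where $L>0$ we use the second formula. At the remaining points $D=0$. Since $D$ is continuous and nonnegative, it is subharmonic in $\C_+$.

For $j=1,2$ we have $|L_j-L_j'|\leq h$, so $D\leq h$ by \eqref{tripod}. Also, for $j=1,2$, the sum $L_j+L_3$ equals $0$ or $2L_3$, and hence lies in $[0,2g]$. Since $L_3-L_3'=g-g'$, we get $D\leq3\max(g,g')$, which tends to zero at the origin. The maximum principle gives $D=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Atom}]
We may assume that $\mu_0:=\mu_a(\{\xi_0\})>0$. Define $N_n>0$ by
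\[
\sum_{j=1}^3|\theta_n^{(j)}(\xi_0)|\,N_n^{-j-1}=1 .
\]
Then $N_n^4\geq48t_n\to\infty$. Put $z_n(\zeta):=\xi_0+\zeta/N_n$. Along a subsequence, the real polynomials $N_n^{-1}(\theta_n(z_n(\zeta))-\theta_n(\xi_0))$ converge to a nonconstant polynomial $\Theta$. Consider
\[
p^n_\pm:=-N_n^{-1}\log|\psi^n_\pm(z_n)|,\qquad g_n:=N_n^{-1}\log\|T_n(z_n)\| .
\]
By (P4) and Lemma \ref{NoBdry}, we have in $L^1_\loc(\C_+)$
\begin{equation}\label{blow}
-N_n^{-1}\log|a(z_n)|\to h=\mu_0K(\cdot,0),\qquad N_n^{-1}\log|\psi^0_\pm(z_n)|\to0 .
\end{equation}

The functions $p^n_\pm\geq0$ are superharmonic, and $p^n_-+p^n_+\leq-N_n^{-1}\log|a(z_n)|$. The functions $g_n\geq0$ are subharmonic. For $|\zeta|\leq2R$, \eqref{Key} gives $\|aT_n\|(z_n)\leq e^{C_RN_n}$. Lemma \ref{Maj}, with $r=2R/N_n$, and \eqref{blow} then give $g_n\leq C_R'\ima\zeta$ for $|\zeta|\leq R$. Along a further subsequence, $p^n_\pm\to p_\pm$ and $g_n\to g$, in $L^1_\loc$ and almost everywhere, with $p_\pm$ superharmonic and $g$ subharmonic. We may assume that \eqref{blow} also holds almost everywhere.

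Let us check \eqref{trop}. The three matrices in \eqref{Key} have norms
\[
|e^{-i\theta_n/2}\psi^n_-||\psi^0_+|,\qquad|e^{i\theta_n/2}\psi^n_+||\psi^0_-|,\qquad|a|\,\|T_n\| .
\]
Evaluated at $z_n$, their logarithms divided by $N_n$ tend to $L_j-\frac12h$ for $j=1,2,3$. The triangle inequality gives $L_k\leq\max(L_i,L_j)$. The inequality $L_1+L_2\geq0$ comes from $|a|\leq|\psi^n_-||\psi^n_+|$. By \eqref{T0} and $\|T_n^{-1}\|=\|T_n\|$, we have $|\psi^0_\pm|\leq\|T_n\|\,|e^{\pm i\theta_n/2}\psi^n_\pm|$. This gives $L_1+L_3\geq0$ and $L_2+L_3\geq0$. All these are inequalities between subharmonic functions that hold almost everywhere, so they hold everywhere.

Thus Lemma \ref{Rigid} applies, and the total masses $\mu_\pm:=\mu[p_\pm](\overline\C_+)$ add up to $\mu_0$. Let $0\leq f\leq1$ be continuous with compact support in $\overline\C_+$, and let $r>0$. By (P3) and (P4),
\[
\int f\,d\mu[p_\pm]=\lim_n\int f(N_n(\omega-\xi_0))\,d\mu_{\psi^n_\pm}(\omega)\leq\mu_{\Psi_\pm}(\{|\omega-\xi_0|\leq r\}).
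\]
Letting $f\uparrow1$ and $r\downarrow0$, we get $\mu_\pm\leq\mu_{\Psi_\pm}(\{\xi_0\})=\mu_{a_\pm}(\{\xi_0\})$. In view of \eqref{split}, both inequalities are equalities and $\mu_{a_w}(\{\xi_0\})=0$.

Finally, suppose that $x_n=vt_n+O(\log t_n)$. Then
\[
\theta_n'(\xi_0)=O(\log t_n),\qquad\theta_n''(\xi_0)=48\xi_0t_n,\qquad\theta_n'''=48t_n .
\]
Hence $\Theta=\frac12\operatorname{sgn}(\xi_0)\zeta^2$ if $\xi_0\neq0$, and $\Theta=\frac16\zeta^3$ if $\xi_0=0$. By the uniqueness in Lemma \ref{Rigid}, the numbers $\mu_\pm$ depend only on $\xi_0$ and $\mu_0$.
\end{proof}

\begin{rem}
For $\Theta=\pm\frac12\zeta^2$, uniqueness gives $p_-(\zeta)=p_+(-\bar\zeta)$. An atom at $\xi_0\neq0$ is therefore divided equally between $a_-$ and $a_+$.
\end{rem}

\section{Eigenvalues with the limiting velocity}\label{S6}

Let $\la=\xi+i\eta$ be an eigenvalue of $u_0$ with $V(\la)=v$, multiplicity $m$ and norming constant $c_\la$. Let $k_-,k_+,k_0$ be the orders of vanishing of $a_-,a_+,a_w$ at $\la$, so that $k_-+k_++k_0=m$. Put $\hat a_\pm(z):=a_\pm(z)/(z-\la)^{k_\pm}$ and
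\[
\tau:=\lim_n\frac{i\theta_n'(\la)}{t_n}=i(2v+24\la^2)=-16\eta(3\xi+i\eta)\neq0 .
\]

\begin{prop}\label{Eig}
We have $k_0\leq1$. Among the $m$ sequences $x_n-X_{\la,k}(t_n)$, $0\leq k<m$, exactly $k_-$ tend to $+\infty$, exactly $k_+$ tend to $-\infty$, and the remaining $k_0$ are bounded. If $k_0=1$, the norming constant of $w$ at $\la$ is
\begin{equation}\label{cw}
c^w_\la=(-1)^{k_+}\frac{k_+!}{k_-!}\,\frac{\hat a_+(\la)}{\hat a_-(\la)}\,c_\la\,\lim_n e^{i\theta_n(\la)}(\tau t_n)^{k_--k_+}.
\end{equation}
\end{prop}

\begin{proof}
Let $(P,Q)\neq(0,0)$ be polynomials with $\deg P\leq j_1$ and $\deg Q\leq j_2$, where $\deg0=-1$. Then $P-Qe^\zeta$ is a nonzero solution of a linear differential equation of order $j_1+j_2+2$ with constant coefficients. So it vanishes at $0$ to order at most $j_1+j_2+1$. If this order is attained and $j_1,j_2\geq0$, the degrees are exactly $j_1$ and $j_2$, and $P/Q$ is the Pad\'e approximant of $e^\zeta$. In that case the leading coefficient of $Q$ is $(-1)^{j_2}j_1!/j_2!$ times that of $P$.

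Choose $y$ with $\det(y,\psi_+^0(\la))\neq0$. By \eqref{Key},
\[
\psi^n_-(z)=-c(z)e^{i\theta_n(z)}\psi^n_+(z)+O((z-\la)^m),\qquad c(z):=\frac{\det(\psi_-^0(z),y)}{\det(y,\psi^0_+(z))},\quad c(\la)=c_\la .
\]
Here and below, $O(\cdot)$ only records an order of vanishing for fixed $n$. Choose a linear form $l$ with $l\varphi_\pm(\la)\neq0$. By Hurwitz's theorem, $l\psi_\pm^n=\pi^n_\pm G^n_\pm$ in a fixed disc around $\la$. Here $\pi_\pm^n$ is a monic polynomial of degree $k_\pm$ whose roots tend to $\la$, and $G^n_\pm\to\hat a_\pm\,l\varphi_\pm$, which has no zeros in the disc.

Substitute $z=\la+\zeta/(\tau t_n)$, and put $P_n(\zeta):=(\tau t_n)^{k_-}\pi^n_-(z)$ and $Q_n(\zeta):=(\tau t_n)^{k_+}\pi^n_+(z)$. These are monic polynomials whose roots are $o(t_n)$. We obtain
\[
P_n=\Gamma_nQ_nE_n+O(\zeta^m),\qquad\Gamma_n:=-c_\la\frac{G_+^n(\la)}{G_-^n(\la)}\,e^{i\theta_n(\la)}(\tau t_n)^{k_--k_+},
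\]
where $E_n\to e^\zeta$ locally uniformly. Let $A_n\geq\max(1,|\Gamma_n|)$ be the largest modulus of a coefficient of $P_n$ or $\Gamma_nQ_n$. Every limit point $(P,Q)$ of $A_n^{-1}(P_n,\Gamma_nQ_n)$ is nonzero and satisfies
\[
\deg P\leq k_-,\qquad\deg Q\leq k_+,\qquad P-Qe^\zeta=O(\zeta^m).
\]
Hence $m\leq k_-+k_++1$, that is, $k_0\leq1$. For later use, note that \eqref{theta} and \eqref{traj} give
\begin{equation}\label{pos}
|e^{i\theta_n(\la)}|\,t_n^{2k+1-m}=\exp\big(-2\eta\,(x_n-X_{\la,k}(t_n))\big).
\end{equation}

Suppose that $k_0=1$. The order of vanishing is then maximal, and comparing leading coefficients gives $\Gamma_n\to(-1)^{k_+}k_-!/k_+!$. Since $\varphi_-(\la)=-c_\la^w\varphi_+(\la)$, this is \eqref{cw}. As $k_--k_+=2k_-+1-m$, \eqref{pos} shows that $x_n-X_{\la,k_-}(t_n)$ is bounded. The count follows, because $X_{\la,k+1}-X_{\la,k}\to+\infty$.

Suppose now that $k_0=0$. We claim that $\Gamma_n=o(t_n)$ if $k_-\geq1$. Otherwise $A_n\geq|\Gamma_n|\geq\ve t_n$ along a subsequence, for some $\ve>0$. The two top coefficients of $P_n$ are $1$ and $o(t_n)$, so a limit point has $\deg P\leq k_--2$. This gives $m\leq k_-+k_+-1$, a contradiction.

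Similarly, $1/\Gamma_n=o(t_n)$ if $k_+\geq1$. Otherwise $\Gamma_n=O(1/t_n)$ along a subsequence, and a limit point has $\deg Q\leq k_+-2$, which is again impossible. Since $k_--k_+=2k_--m$, \eqref{pos} turns these two estimates into
\[
x_n-X_{\la,k_--1}(t_n)\to+\infty\ \ (\hbox{if }k_-\geq1),\qquad x_n-X_{\la,k_-}(t_n)\to-\infty\ \ (\hbox{if }k_+\geq1).
\]
This is the required count.
\end{proof}

\section{Soliton resolution}\label{S7}

We can now identify all the limit profiles.

\begin{prop}\label{Limits}
There are nonzero constants $c_{j,\la}$ such that, with $S_j$ given by \eqref{Sj}, every convergent sequence satisfies one of the following alternatives.
\begin{enumerate}
\item $|x_n-X_j(t_n)|\to\infty$ for all $j$, and $w=0$.
\item $x_n-X_j(t_n)$ is bounded for exactly one $j$. In this case $a_w=b_{\La_j}$, and $S_j(t_n,x_n+\cdot)\to\sqrt2\,w$ in $C^\infty_\loc$.
\end{enumerate}
Moreover, $S_j(t_n,x_n+\cdot)\to0$ in $C^\infty_\loc$ whenever $|x_n-X_j(t_n)|\to\infty$.
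\end{prop}

\begin{proof}
By Propositions \ref{NonStat}, \ref{Atom} and \ref{Eig}, $\mu_{a_w}=\sum_{\la\in\La}2\ima\la\,\delta_\la$. Here $\La$ is the set of eigenvalues for which some $x_n-X_{\la,k}(t_n)$ is bounded, and all the other sequences $|x_n-X_{\la,k}(t_n)|$ tend to infinity. Distinct trajectories separate, so $\La$ is either empty or one of the sets $\La_j$. Lemma \ref{Inv} gives $a_w=b_\La$ and $\sqrt2\,w=S[\La,c^w](0,\cdot)$.

Suppose that $x_n-X_j(t_n)$ is bounded. Then the measures $\mu_{a_\pm}$ depend only on $u_0$ and $j$. This follows from Proposition \ref{NonStat} off the set $\{V=v_j\}$, from Proposition \ref{Atom} at its real points, and from the count in Proposition \ref{Eig} at its eigenvalues. By (P1), the functions $a_\pm$ depend only on $u_0$ and $j$ as well. For $\la\in\La_j$ we have $k_--k_+=2\ell_j\ima\la$, and we define
\begin{equation}\label{cj}
c_{j,\la}:=(-1)^{k_+}\frac{k_+!}{k_-!}\,\tau^{k_--k_+}\,\frac{\hat a_+(\la)}{\hat a_-(\la)}\,c_\la .
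\end{equation}
By \eqref{cw}, the numbers $c^n_\la:=t_n^{2\ell_j\ima\la}c_{j,\la}e^{i\theta_n(\la)}$ converge to $c^w_\la$. Since $w$ is real, this also shows that $c_{j,-\bar\la}=\bar c_{j,\la}$. By Definition \ref{DefS}, $S_j(t_n,x_n+\cdot)=S[\La_j,c^n](0,\cdot)$. The convergence in (2) now follows from Lemma \ref{LS}.

Finally, $S_j(t,X_j(t)+\cdot)=S[\La_j,\tilde c(t)](0,\cdot)$ with $|\tilde c_\la(t)|=|c_{j,\la}|$. So the last statement also follows from Lemma \ref{LS}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
Suppose that \eqref{Res} fails. Then there are $\ve>0$ and arbitrarily large $J$ for which some convergent sequence satisfies
\[
\Big\|\chi\,\Big(u-\sum_{j\leq J}S_j\Big)(t_n,x_n+\cdot)\Big\|_{H^\sigma}\geq\ve .
\]
Let $w_J\in\mathcal O$ be its limit profile. By \eqref{compact} and Proposition \ref{Limits}, the left side tends to zero unless alternative (2) holds with an index $j(J)>J$. Hence
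\[
a_{w_J}=b_{\La_{j(J)}},\qquad\|\sqrt2\,\chi w_J\|_{H^\sigma}\geq\ve .
\]
If there are finitely many trajectories, this is already a contradiction. Otherwise, by \eqref{compact}, a subsequence of $w_J$ converges weakly to some $w_\infty\neq0$.

Each eigenvalue $\la$ belongs to exactly $m_\la$ of the sets $\La_j$, so $\prod_j|b_{\La_j}|\geq|a|$. Thus $|b_{\La_j}|\to1$ as $j\to\infty$, away from the eigenvalues. Lemma \ref{Fact}, applied along a further subsequence, gives $|a_{w_\infty}|\equiv1$. Then $w_\infty=0$ by Lemma \ref{Inv}, a contradiction. This proves \eqref{Res}.

By \eqref{tail}, $\sum_j\sup_t\|S_j(t)\|_{L^\infty}\leq2\sqrt2\sum_\la m_\la\ima\la\leq\sqrt2\,\mu_a(\overline\C_+)$. For $s\geq0$ this is finite, by the first step of the next proof. For $s>\frac12$, we obtain \eqref{ResInf} from \eqref{Res} with $\frac12<\sigma<s$, since $H^\sigma_\ul\subset L^\infty$.
\end{proof}

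\begin{proof}[\bf Proof of Theorem \ref{T3}]
\emph{Step 1: total mass.} The orbit is bounded and equicontinuous in $L^2$, and the solution of \eqref{Ric} tends to zero in $L^\infty$ as $\ka\to\infty$. Hence $2\ka m\to-q(t)$ in $L^2$, uniformly in $t$. By \eqref{Ric2} and its analogue for $\psi_+$,
\begin{equation}\label{half}
\lim_{\ka\to\infty}\ \sup_{t,x}\Big|2\ka\log\psi_{+,2}(i\ka;t,x)+\int_x^\infty q^2(t)\Big|=0 .
\end{equation}
Letting $x\to-\infty$, we get $-2\ka\log|a(i\ka)|\to\|q\|_{L^2}^2$.

Now $\ka K(i\ka,\omega)\to1$ for each $\omega$, so $\mu_a$ is finite by Fatou's lemma. In particular $\ima\omega$ is bounded on its support. Also $\ka K(i\ka,\omega)\leq4$ for $\ima\omega\leq\ka/2$. By dominated convergence,
\[
-\ka\log|f(i\ka)|\to\mu_f(\overline\C_+)\qquad\hbox{for }f=a\hbox{ and }f=a_\pm .
\]
Taking $f=a$, we get $4\mu_a(\overline\C_+)=\|u_0\|^2_{L^2}$.

\emph{Step 2: proof of \eqref{Mass}.} Take any convergent sequence with $x_n=vt_n$. Since $\mu_a(\{V=v\})=0$, Proposition \ref{NonStat} and Lemma \ref{Inv} give $w=0$. Thus $\Psi_+=a_+e_2$, and $\mu_{a_+}$ is the restriction of $\mu_a$ to $\{V>v\}$. Letting $n\to\infty$ and then $\ka\to\infty$ in \eqref{half}, we get \eqref{Mass}.

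\emph{Step 3: proof of \eqref{Cone}.} Let $v>0$. The set $\{V>v/2\}$ lies in $\{\eta>\sqrt{v/8}\}$, so it contains finitely many eigenvalues. Choose $v'\in(0,v)$ such that no eigenvalue has velocity in $[v',v]$.

For $v_j>v$ the set $\La_j$ is finite. The functions $S_j(t,X_j(t)+\cdot)$ then stay in a bounded subset of the Schwartz class, and $\|S_j(t)\|_{L^2}^2=8\sum_{\La_j}\ima\la$ by Step 1. Proposition \ref{Limits} gives $\int(u-S_j)S_j\,dx\to0$. Put $r:=u-\sum_{v_j>v}S_j$. Expanding the square and using \eqref{Mass}, we find
\[
\lim_{t\to+\infty}\int_{v't}^\infty r^2(t)=4\mu_a(\{V>v'\})-8\sum_{V(\la)>v}m_\la\ima\la=0 .
\]
This is \eqref{Cone} for $s=0$. For $s=1$, let $\chi_0$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The family $\chi_0(\cdot-v't)\,r(t)$ is equicontinuous in $H^1$ and tends to zero in $L^2$. Hence it tends to zero in $H^1$.
\end{proof}

\section{Asymptotic stability of breathers}\label{S8}

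\begin{proof}[\bf Proof of Theorem \ref{T1}]
Put $\la_0:=\frac12(\al+i\bt)$. The unperturbed breather has $a=b_{\{\la_0,-\bar\la_0\}}$ and $c_{\la_0}=1$. All limits in the next two paragraphs are taken as $\ve_0\to0$, uniformly in $u_0$.

By Lemma \ref{Jost}(2) and Hurwitz's theorem, $u_0$ has a simple eigenvalue $\la^*=\frac12(\al^*+i\bt^*)$ with $\la^*\to\la_0$ and $c_{\la^*}\to1$. Moreover, $a/b_{\{\la^*,-\bar\la^*\}}\to1$ locally uniformly in $\C_+$. Let $j$ be the index of the trajectory $X_j(t)=-\ga^*t$. By \eqref{traj}, $\La_j$ consists of the eigenvalues with velocity $-\ga^*$ and odd multiplicity.

Along this trajectory $a_w$ vanishes at $\la^*$ and $-\bar\la^*$. Therefore
\[
1\geq|a_\pm|\geq|a/b_{\{\la^*,-\bar\la^*\}}|\to1 .
\]
Together with the uniform normalization at $i\infty$ in Lemma \ref{Fact}, this gives $a_\pm\to1$ locally uniformly. By \eqref{cj}, $c_{j,\la^*}=c_{\la^*}a_+(\la^*)/a_-(\la^*)\to1$. We can thus write $c_{j,\la^*}=e^{i\al^*x_1^*-\bt^*x_2^*}$ with $x_1^*,x_2^*\to0$, and this defines $B^*$.

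If $\La_j=\{\la^*,-\bar\la^*\}$, then $S_j=B^*$, and \eqref{AS} follows from Proposition \ref{Limits} and \eqref{compact}. If $\La_j$ is larger, every weak limit of $u(t,\cdot-\ga^*t)$ has more than two eigenvalues. Since the limits of $B^*(t,\cdot-\ga^*t)$ are breather profiles, \eqref{AS} fails. This proves (2).

Suppose that $\ga<0$. We may assume that $\ve<|\ga|/2$. By \eqref{cone}, the eigenvalues with $V\geq\ve$ lie in a fixed compact subset of $\C_+$. For $\ve_0$ small they are therefore exactly $\la^*$ and $-\bar\la^*$. Hence \eqref{AS} holds, and \eqref{Cone} with $v=\ve$ gives the rest of (1).

Finally, suppose that $\ga\geq0$. Take $\eta_n\downarrow0$ with $\eta_n<\bt/2$, and let $\la_n=\xi_n+i\eta_n$, where $\xi_n>0$ and $12\xi_n^2=4\eta_n^2+\ga$. Then $V(\la_n)=-\ga$. Define
\[
u_n:=S\big[\{\la_0,-\bar\la_0,\la_n,-\bar\la_n\},1\big].
\]
By Proposition \ref{Limits}, every weak limit of $u_n(t,\cdot-\ga t)$ as $t\to+\infty$ has four eigenvalues, so it is not a breather profile.

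By \eqref{tail}, $u_n(0)\to B(0,\cdot\,;\al,\bt,0,0)$ uniformly. The masses $8\bt+16\eta_n$ converge to that of the breather, so the convergence also holds in $L^2$. By the trace formulas (see \cite{FT,KT2}), each polynomial conserved quantity of $u_n$ is a constant multiple of $\sum_\la\ima\la^{k}$ for some $k$, and so is bounded in $n$. These quantities control all the integer Sobolev norms. Interpolation gives convergence in every $H^s$.
\end{proof}

\appendix

\section{Equicontinuity in the energy space}\label{App}

Let $q$ range over a bounded subset of $H^1$, and let $m$ solve \eqref{Ric}. Then $\|m\|_{L^\infty}=O(\ka^{-1})$. The functions $-2\ka m$ and $2\ka R_\ka^*q$ are bounded in $L^\infty$, and both differ from $q$ by $O(\ka^{-1})$ in $L^2$. Letting $x\to+\infty$ in \eqref{Ric2}, and using the unitary Fourier transform, we find
\[
\log a(i\ka)=-\int qR_\ka q-\int(R_\ka^*q)\,qm^2=-\int\frac{2\ka|\hat q|^2}{4\ka^2+\xi^2}\,d\xi-\frac1{(2\ka)^3}\int q^4+O(\ka^{-4}).
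\]
Multiplying by $(2\ka)^3$ and rearranging,
\[
\int\frac{\xi^4|\hat q|^2}{4\ka^2+\xi^2}\,d\xi=-(2\ka)^3\log a(i\ka)-4\ka^2\int q^2+\int(q_x^2-q^4)+O(\ka^{-1}).
\]
The first three terms on the right are conserved. So the left side at time $t$ is at most its value at time $0$ plus $O(\ka^{-1})$, uniformly in $t$. That value tends to zero as $\ka\to\infty$. Since the left side dominates $\frac12\int_{|\xi|>2\ka}\xi^2|\hat q|^2$, the orbit is equicontinuous in $H^1$.

\end{document}
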